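\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\def\R{\mathbb R}
\def\F{\mathbb F}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\Aa{\mathcal A}
\def\Na{\mathcal N}
\def\e{\varepsilon}
\def\Hl{H_{\mathrm{loc}}}
\def\Mob{\operatorname{Mob}}

\begin{document}

\title{On the Invariance of Classical and Free Entropy Dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guionnet and Shlyakhtenko proved that the classical entropy dimension of
a measure is a fractal dimension, and so is invariant under bi-Lipschitz
maps. We find the necessary and sufficient condition on the regularizing
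noise for their formula to hold for all measures. We then study their
theorem in the free setting. We prove that Voiculescu's original free
entropy dimension $\delta$ is invariant under algebraic, and even
analytic, changes of generators. The fractal formula, however, is false:
$\delta$ can exceed the packing dimension $\delta_0$ by an arbitrary
amount. The non-microstates dimension $\delta^*$ is not invariant even
under a rescaling of the generators, and it can exceed $\delta$ by an
arbitrary amount. The examples generate the von Neumann algebra of a
residually finite group.
\end{abstract}

\maketitle

\section{Introduction.}

Let $X=(X_1,\dots,X_n)$ be bounded self-adjoint elements of a tracial von
Neumann algebra, and let $S$ be a standard semicircular $n$-tuple free
from $X$. Voiculescu \cite{V2} defined the free entropy dimension of $X$ by
\[
\delta(X)=n+\limsup_{\e\to0}\frac{\chi(X+\e S)}{|\log\e|}.
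\]
Replacing $\chi(X+\e S)$ by the entropy in the presence of $S$ gives the
modified dimension $\delta_0$ of \cite{V3}. The free Fisher information
$\Phi^*$ of \cite{V5} gives the non-microstates dimension
\[
\delta^*(X)=n-\liminf_{t\to0}\frac1{|\log t|}\int_t^1\Phi^*(X+\sqrt u\,S)\,du .
\]
One has $\delta_0\le\delta\le\delta^*$, the second inequality by
\cite{BCG}. Of the three, $\delta_0$ is the best understood. It depends
only on the algebra generated by $X$ \cite{V98}, and Jung \cite{Ju} showed
that it is a fractal dimension:
\begin{equation}\label{jung}
\delta_0(X)=\limsup_{\e\to0}\frac{\mathbb K_\e(X)}{|\log\e|}.
\end{equation}
Here $\mathbb K_\e(X)$ is the exponential growth rate, at speed $N^2$, of
the $\e$-covering numbers of the $N\times N$ microstate spaces of $X$ in
the normalized Hilbert--Schmidt norm.

Guionnet and Shlyakhtenko \cite{GS} introduced the classical counterpart
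of $\delta$ and $\delta^*$. For probability measures $\mu,\nu$ on $\R^n$
it is
\[
\delta_c(\mu)=n-\liminf_{t\to0}\frac{H(\mu*\nu_t)}{|\log t|},
\qquad H(p\,dx)=\int p\log p\,dx,
\]
where $\nu_t$ is the dilation of $\nu$ by $t$. Their main theorem states
that if $H(\nu)$ is finite and $\mu,\nu$ have logarithmic moments, then
\begin{equation}\label{gs}
\delta_c(\mu)=\limsup_{t\to0}\frac{E_t(\mu)}{|\log t|},\qquad
E_t(\mu)=-\int\log\mu\big(x+[-t,t]^n\big)\,d\mu(x).
\end{equation}
Hence $\delta_c$ does not depend on $\nu$ and is invariant under
bi-Lipschitz changes of variables. The right side of \eqref{gs} is
R\'enyi's upper information dimension (see \cite{WV}). The most general
version of \eqref{gs} known to us is due to Stotz and B\"olcskei
\cite{SB}. It asks that the noise have finite differential entropy and
that its integer part have finite Shannon entropy.

In the first part of this paper we find the exact hypothesis. Formula
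\eqref{gs}, written in terms of mutual information, holds for every $\mu$
if and only if $\nu$ has a density $p$ with
\[
\Hl(\nu):=\sum_Q\int_Q p\log\frac{p}{\nu(Q)}\,dx<\infty,
\]
the sum being over the unit cubes of the integer lattice (Theorem
\ref{thm:classical}).

One would most like to have the theorem of \cite{GS} for $\delta$ and
$\delta^*$ themselves, and the rest of the paper is devoted to this. In
the second part we prove invariance for $\delta$. If each of two tuples
$X,Y$ is an absolutely convergent power series in the other, then
\[
\delta(X)=\delta(Y)
\]
(Theorem \ref{thm:inv}). In particular $\delta$ is an algebraic invariant.
As recalled in \cite{GS}, this was known for the modified dimension.

In the third part we show that the fractal formula fails for $\delta$, and
that both it and invariance fail for $\delta^*$. We construct a residually
finite group $\Gamma$ with the following properties. For every $m$, the
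algebra $L\Gamma$ has a generating tuple $V$ with
\[
\delta_0(V)\le2,\qquad\delta(V)\ge m
\]
(Theorem \ref{thm:delta0}). It also has a generating $n_0$-tuple $X$ such
that, for every $R$, some tuple $Y$ in $L\Gamma$ satisfies
\[
\delta^*(\theta X,Y)\ge R\ \text{ for small }\theta>0,\qquad
\delta^*(\theta X,Y)\le n_0+1\ \text{ for large }\theta
\]
(Theorem \ref{thm:star}). So $\delta^*$ is not an algebraic invariant.
It also follows that $\delta_0$, $\delta$ and $\delta^*$ are pairwise
different on Connes-embeddable tuples. We do not decide whether $\delta$
is invariant under changes of generators that are merely Lipschitz, nor
whether $S$ can be replaced in its definition by any tuple of finite free
entropy.

Two recent results should be compared with these. The isomorphism of the
free group factors \cite{O1} shows that none of the three dimensions is an
invariant of the von Neumann algebra; it does not concern algebraic changes
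of generators. Examples with $-\infty<\chi<\chi^*$ are given in
\cite{O2,Je}. As their entropy is finite, all three dimensions of those
tuples equal the number of variables. We use neither result, but an
expansion in free cumulants, which is the main tool for bounding $\Phi^*$
in \cite{O2,Je}, also starts the proof of our Proposition \ref{prop:real}.
That proposition underlies both the second and the third part. Our
examples were suggested by the gaps between optimal and low-degree
polynomial estimation in statistics, as in \cite{SW}.

\section{The fractal formula for an arbitrary noise.}

In this section $X$ and $Z$ are independent random vectors in $\R^n$ with
laws $\mu$ and $\nu$. We write $I$ for mutual information and $\mathsf H$
for Shannon entropy, and for $0<t\le1$ we put
\[
I_t(\mu,\nu)=I(X;X+tZ),\qquad \mathsf H_t=\mathsf H(\lfloor X/t\rfloor).
\]
When the entropies are finite, $I_t=H(\nu)+n|\log t|-H(\mu*\nu_t)$. Thus
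$\delta_c(\mu)=\limsup I_t/|\log t|$, an expression which makes sense for
all $\mu$ and $\nu$. We set $\Hl(\nu)=\infty$ if $\nu$ has no density. In
all cases $\Hl(\nu)$ is the mean relative entropy of the law of the
fractional part $\{Z\}$, given $\lfloor Z\rfloor$, with respect to the
uniform law on $[0,1)^n$.

\begin{lem}\label{lem:cl}
For $R>0$ put $\pi_R=\nu([-R,R]^n)$. Then
\begin{gather*}
E_t(\mu)\le\mathsf H_t\le E_t(\mu)+n\log3,\\
\pi_R\big(\mathsf H_t-n\log(2R+2)\big)-\log2\le I_t(\mu,\nu)
\le\mathsf H_t+\Hl(\nu)+n\log2 .
\end{gather*}
\end{lem}

\begin{proof}
Replacing $X$ by $X/t$, we may take $t=1$. Let $Q(x)$ be the lattice cube
containing $x$, and $Q^*(x)$ its union with its neighbors. Then
$Q(x)\subset x+[-1,1]^n\subset Q^*(x)$. By Jensen's inequality,
\[
\int\log\frac{\mu(Q^*(x))}{\mu(Q(x))}\,d\mu(x)\le\log\sum_Q\mu(Q^*)=n\log3 .
\]
This gives the first line, which is standard.

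Revealing whether $Z\in[-R,R]^n$ increases the information by at most
$\log2$. On that event, $X+Z$ leaves at most $(2R+2)^n$ possible values for
$\lfloor X\rfloor$. This gives the lower bound on $I_1$. For the upper bound,
\[
I_1\le I(X;X+Z,\lfloor X\rfloor,\lfloor Z\rfloor)
\le\mathsf H_1+I\big(\{X\};\{X\}+\{Z\}\,\big|\,\lfloor X\rfloor,\lfloor Z\rfloor\big).
\]
Mutual information is at most the mean relative entropy of the conditional
output law with respect to any fixed law. Using the uniform law on
$[0,2]^n$ bounds the last term by $\Hl(\nu)+n\log2$.
\end{proof}

\begin{thm}\label{thm:classical}
For a probability measure $\nu$ on $\R^n$ the following are equivalent.

(a) $\Hl(\nu)<\infty$.

(b) For every probability measure $\mu$, either $I_t(\mu,\nu)$ and
$E_t(\mu)$ are both infinite for all $t\le1$, or both are finite and
$I_t(\mu,\nu)=E_t(\mu)+o(|\log t|)$ as $t\to0$.

(c) For $\mu$ uniform on $[0,1]^n$, $I_t(\mu,\nu)$ is finite for some $t\le1$.
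\end{thm}

\begin{proof}
We have $\mathsf H_1-n\log2\le\mathsf H_t\le\mathsf H_1+n\log(2+1/t)$. So
$\mathsf H_t$ is either always infinite or $O(|\log t|)$. Letting $t\to0$
and then $R\to\infty$ in Lemma \ref{lem:cl} shows that (a) implies (b).
Clearly (b) implies (c).

Now let $X$ be uniform. Conditioning on whether $X\in[0,t]^n$ gives
$I_t\ge t^nI_1$. Given $X+Z$, the vector $\lfloor Z\rfloor$ takes at most
$2^n$ values. Hence
\[
I_1+n\log2\ge I\big(X;\{X+Z\},\lfloor Z\rfloor\big)=\Hl(\nu),
\]
where the equality holds because $\{X+Z\}$ is uniform given
$\lfloor Z\rfloor$. Thus (c) implies (a).
\end{proof}

\begin{example}
Let $(p_k)$ be a probability vector of infinite Shannon entropy.
(i) The density $\sum p_k1_{[k,k+1)}$ has $\Hl=0$. The formula holds for
this noise, to which neither \cite{GS} nor \cite{SB} applies.
(ii) The uniform law on $\bigcup[k,k+p_k]$ has $H=0$ and $\Hl=\infty$.
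So finiteness of $H(\nu)$ is neither necessary nor sufficient.
\end{example}

\section{Small perturbations of a semicircular family.}

The result of this section is that a law whose cumulants over an algebra
$D$ are close enough to those of a free semicircular family can be realized
by self-adjoint elements of $D*L\F_\infty$. Positivity of the law is not
assumed.

For a tuple $x$ we write $\|x\|=\max\|x_i\|$ and
$\|x\|_p^p=\sum\tau(|x_i|^p)$. Let $D\subset(M,\tau)$ be tracial von Neumann
algebras. We denote by $E$ the conditional expectation onto $D$, by
$\kappa_p$ the $D$-valued free cumulants \cite{Sp}, and by
$D\langle t\rangle$ the noncommutative polynomials in $t_1,\dots,t_n$ with
coefficients in $D$.

\begin{defn}
A tuple $x\in M^n$, not necessarily self-adjoint, is \emph{$K$-regular over
$D$} if $\|x\|\le K$ and the following holds. For all $p\ge1$ and
$i_1,\dots,i_p$ there are contractions $u_{\alpha,l}\in D$ and scalars
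$c_\alpha$ with $\sum|c_\alpha|\le K^p$ such that
\[
\tau\big(\kappa_p(x_{i_1}b_1,\dots,x_{i_p}b_p)\big)
=\sum_\alpha c_\alpha\prod_{l=1}^p\tau(u_{\alpha,l}b_l),
\qquad b_1,\dots,b_p\in D.
\]
\end{defn}

\begin{prop}\label{prop:real}
Given $n$ and $K$, there is $\theta_0>0$ with the following property. Let
$x\in M^n$ be $K$-regular over $D$, and suppose that
$\tau(P(x_1^*,\dots,x_n^*))=\tau(P(x))$ for all $P\in D\langle t\rangle$. Let
$s$ be a standard semicircular $n$-tuple free from $M$, and let
$0\le\theta\le\theta_0$. Then there is a self-adjoint $n$-tuple $z$ in
$D*L\F_\infty$ with $\|z\|\le3$ and
\[
\tau(P(z))=\tau(P(s+\theta x)),\qquad P\in D\langle t\rangle .
\]
\end{prop}

For one variable and $D=\mathbb C$, positivity of such perturbations goes
back to Bercovici and Voiculescu \cite{BV}. Steps 2 and 3 below adapt the
free diffusion of \cite{GS2} and the uniqueness argument of \cite{GM}.

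\begin{proof}
Choose $\theta_0$ so that $\sum_{p\ge1}p(6nK\theta_0)^p\le1/2$. Then
$y=s+\theta x$ has norm at most $3$. Let $\Aa$ be the weighted $\ell^1$
space on the formal words $u_0t_{i_1}u_1\cdots t_{i_q}u_q$, where the $u_l$
are contractions in $D$ and a word of degree $q$ has norm $4^q$. It is a
Banach $*$-algebra. The functional $\phi(P)=\tau(P(y))$ is tracial and is
bounded by $3^q$ on words of degree $q$. By the hypothesis on $x^*$, it
satisfies $\phi(P^*)=\overline{\phi(P)}$.

Let $\partial_i$ be the free difference quotient in $t_i$, vanishing on the
coefficients. The operators
\[
T_i=(\phi\otimes1)\partial_i,\qquad T_i'=(1\otimes\phi)\partial_i
\]
have norm at most $\sum_{j\ge0}3^j4^{-j-1}=1$ on $\Aa$.

\emph{Step 1: conjugate variables.} For a word $P$, the moment-cumulant
formula, sorted by the block of the first letter, reads
\[
\phi(t_iP)=\sum_{p\ge1}\ \sum_{P=P_1t_{j_1}P_2\cdots t_{j_{p-1}}P_p}
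\tau\big(\kappa_p(y_iEP_1(y),y_{j_1}EP_2(y),\dots,y_{j_{p-1}}EP_p(y))\big).
\]
The cumulants of $s$ and $\theta x$ add, and the only nonzero cumulants of
$s$ are $\kappa_2(s_ib,s_i)=\tau(b)$. By regularity we obtain
\begin{equation}\label{stein}
\phi(t_iP)=\phi(T_iP)+\sum_\beta c_{i,\beta}\,\phi(L_\beta P),\qquad P\in\Aa.
\end{equation}
Each $L_\beta$ has the form $u_pT_{j_{p-1}}u_{p-1}\cdots T_{j_1}u_1$, with
contractions $u_l$ acting by left multiplication. The coefficients of the
terms with a given $p$ have total modulus at most $(nK\theta)^p$.

For $\xi\in\Aa^n$ with $\max\|\xi_j\|\le5$, put
\[
\Delta_j(P)=\phi(\xi_jP)-\phi(T_jP),\qquad R_jQ=Q\xi_j-T_j'Q,
\]
and $\|\Delta\|=\max\|\Delta_j\|$. Then $\|R_j\|\le6$, and the Leibniz rule gives
\[
\phi(Q\,T_jP)=\phi((R_jQ)P)-\Delta_j(PQ).
\]
Apply this identity $p-1$ times. With
$Q_\beta(\xi)=R_{j_1}(\cdots R_{j_{p-1}}(u_p)u_{p-1}\cdots)u_1$, we get
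\[
|\phi(L_\beta P)-\phi(Q_\beta(\xi)P)|\le p6^p\|\Delta\|\,\|P\|.
\]
Moreover $\|Q_\beta(\xi)\|\le6^p$, and $Q_\beta$ is $p6^p$-Lipschitz in $\xi$.
By the contraction principle, the system
$\xi_i=t_i-\sum_\beta c_{i,\beta}Q_\beta(\xi)$ has a solution, and
$\eta=\xi-t$ satisfies $\|\eta_i\|\le1/2$. For this $\xi$, equation
\eqref{stein} gives $\|\Delta\|\le\|\Delta\|/2$. Therefore
\begin{equation}\label{sd}
\phi(\xi_iP)=\phi\otimes\phi(\partial_iP),\qquad P\in\Aa .
\end{equation}
The tuple $\xi^*$ also satisfies \eqref{sd}. Replacing $\xi$ by
$(\xi+\xi^*)/2$, we may assume that it is self-adjoint.

\emph{Step 2: a stationary diffusion.} Realize $L\F_\infty$ as the algebra of
a two-sided $n$-dimensional free Brownian motion $B$, and consider the equation
\[
z_v=\sqrt2\int_{-\infty}^ve^{u-v}\,dB_u-\int_{-\infty}^ve^{u-v}\eta(z_u)\,du,
\qquad v\in\R.
\]
The first term has norm $2$. On tuples of norm at most $3$, the function
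$\eta$ is bounded by $1/2$, and it is $1/2$-Lipschitz since
$q3^{q-1}\le4^q$. So there is a unique solution among norm-continuous adapted
self-adjoint paths bounded by $3$. By uniqueness it is stationary, jointly
with $D$. It satisfies $dz_v=\sqrt2\,dB_v-\xi(z_v)\,dv$.

Put $\psi(P)=\tau(P(z_0))$, and let $\mathcal D_i$ be the cyclic derivatives.
The free It\^o formula \cite{BS} and stationarity give, for every word $P$,
\begin{equation}\label{cyc}
\sum_i\psi(\xi_i\mathcal D_iP)=\sum_i\psi\otimes\psi(\partial_i\mathcal D_iP).
\end{equation}

\emph{Step 3: uniqueness.} By \eqref{sd}, $\phi$ also satisfies \eqref{cyc}.
The bounded tracial functional $\sigma=\psi-\phi$ vanishes in degree $0$. For
a word $P$ of degree $q\ge1$, subtraction gives
\[
q\sigma(P)=\sum_i\Big[-\sigma(\eta_i\mathcal D_iP)
+(\sigma\otimes\psi+\phi\otimes\sigma)(\partial_i\mathcal D_iP)\Big].
\]
We have $\sum\|\mathcal D_iP\|\le q4^{q-1}$, and $(1\otimes\psi)\partial_i$ is
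a contraction for the same reason as $T_i'$. Hence
$\|\sigma\|\le\frac14(\frac12+2)\|\sigma\|$, so $\sigma=0$. Take $z=z_0$.
\end{proof}

\section{Analytic invariance of $\delta$.}

We show here that a semicircular perturbation of $f(X)$ can be produced, with
exactly the right law, from a smaller semicircular perturbation of $X$ and
fresh semicircular variables. Microstates for the latter then yield
microstates for the former.

Convergence of random matrices will mean convergence in probability of all
normalized mixed moments, possibly along a subsequence of the sizes $N$. We
denote by $S_N$ an independent GUE tuple. The following fact is a standard
consequence of asymptotic freeness, Kaplansky's density theorem and a
diagonal argument.
\begin{itemize}
\item[(M)] Let $A_N$ be a countable family of random matrices, each bounded
in norm uniformly in $N$, converging to a generating family $A$ of $D$. For
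any self-adjoint tuple $z$ in $D*L\F_\infty$ there are self-adjoint random
matrices $z_N$ with $\|z_N\|\le\|z\|$ and $(A_N,z_N)\to(A,z)$.
\end{itemize}

\begin{lem}\label{lem:vol}
Let $U_N$ be uniformly bounded self-adjoint random $n$-tuples converging to
$U$, and let $q_N=\sup_y\PP(\|U_N-y\|_2\le\e)$. Then, with $C$ depending only
on $n$,
\[
\chi(U+\e S)\ge n\log\e+\limsup_N N^{-2}\log(1/q_N)-C.
\]
\end{lem}

\begin{proof}
The density of $U_N+\e S_N$ at $y$ is
\[
(N/2\pi\e^2)^{nN^2/2}\,\E\exp\big(-N^2\|U_N-y\|_2^2/2\e^2\big).
\]
A ball of radius $j\e$ is covered by $(3j)^{nN^2}$ balls of radius $\e$. So the
expectation is at most
$q_N\sum_{j\ge1}e^{-N^2(j-1)^2/2}(3j)^{nN^2}\le C^{N^2}q_N$. With probability
tending to one, $U_N+\e S_N$ lies in any given microstate space of $U+\e S$
with a large norm cutoff. That space therefore has volume at least
$(\e/C\sqrt N)^{nN^2}/q_N$.
\end{proof}

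We say that $Y$ is an \emph{analytic function} of $X$ if
$Y_j=\sum_wc_{j,w}w(X)$, the sum being over noncommutative monomials, and
$\sum_w|c_{j,w}|R^{|w|}<\infty$ for some $R>\|X\|$.

\begin{thm}\label{thm:inv}
Let $X=(X_1,\dots,X_n)$ and $Y=(Y_1,\dots,Y_m)$ be self-adjoint tuples, each
an analytic function of the other. There are $\theta,C>0$ such that for all
small $\e$,
\begin{equation}\label{comp}
\chi(Y+\sqrt2\,\e S)-m\log\e\ \ge\ \chi(X+\theta\e S)-n\log\e-C.
\end{equation}
Consequently $\delta(X)=\delta(Y)$. In particular, this holds whenever $X$ and
$Y$ generate the same unital algebra.
\end{thm}

\begin{proof}
Write $Y=f(X)$ and $X=g(Y)$, with self-adjoint series $f$ and $g$. Let
$c_{j,w}$ and $R$ be the coefficients and radius for $f$. Fix $R_0$ and
$\rho_0>0$ with $\|X\|+2\rho_0<R_0\le R-2\rho_0$. Let $S,S',s$ be standard
semicircular tuples of lengths $n,n,m$, free from each other and from $X$. For
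$0<\rho\le\rho_0$ put
\[
\tilde X=X+\rho S,\qquad D=W^*(\tilde X),\qquad
x=\rho^{-1}\big(f(\tilde X+i\rho S')-f(\tilde X)\big).
\]
As for the classical heat equation, the imaginary perturbation serves to undo
the real one.

We claim that $x$ is $K$-regular over $D$, with $K$ independent of $\rho$.
Each $x_j$ is a sum of terms $\gamma\,u_0S'_{i_1}u_1\cdots S'_{i_q}u_q$ with
$q\ge1$ and contractions $u_l\in D$. By convexity,
\[
\sum|\gamma|2^q\le\sum_w|c_{j,w}|\frac{(R_0+2\rho)^{|w|}-R_0^{|w|}}\rho
\le\rho_0^{-1}\max_j\sum_w|c_{j,w}|R^{|w|}=:K.
\]
Take $p$ such monomials $M_1,\dots,M_p$, of degrees $q_1,\dots,q_p$. We use the
formula for cumulants of products \cite{Sp2}. It expresses
$\tau(\kappa_p(M_1b_1,\dots,M_pb_p))$ as a sum over the noncrossing pairings of
equal letters $S_i'$ that connect all $p$ monomials. There are at most
$2^{q_1+\dots+q_p}$ of these. A pairing cuts the disc into regions, and it
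contributes the product over the regions of the trace of the product of the
coefficients on their boundary. No region contains two of the $b_l$, since a
chord joining them would disconnect the monomials. So each contribution has the
form $c\prod\tau(u_l'b_l)$ with $|c|\le1$ and $\|u_l'\|\le1$. This proves the
claim.

The automorphism $S'\mapsto-S'$ fixes $D$ and sends $x$ to $x^*$. Let
$\theta=\theta_0(m,K)$ and $\rho=\theta\e$, and let $z$ be given by Proposition
\ref{prop:real}. Then $U=f(\tilde X)+\e z$ has the same moments as
\[
f(\tilde X)+\e(s+\theta x)=f\big(X+\rho(S+iS')\big)+\e s .
\]
The tuple $S+iS'$ is free from $(X,s)$, and all its free cumulants without
adjoints vanish. It can therefore be erased from these moments. Hence $U$ has
the law of $Y+\e s$.

To prove \eqref{comp} we may assume $\chi(\tilde X)>-\infty$. Since
$\|\tilde X\|<R_0$, this entropy can be computed with norm cutoff $R_0$
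\cite{V2}. Along a subsequence, choose microstate spaces $\Omega_N$ for
$\tilde X$ whose precision tends to infinity and such that
\[
N^{-2}\log\operatorname{vol}\Omega_N+\tfrac n2\log N\to\chi(\tilde X).
\]
Let $A_N$ be uniform on $\Omega_N$, let $z_N$ be given by (M), and put
$U_N=f(A_N)+\e z_N$. Then $U_N\to U$.

Choose $R_1$ strictly between $\|Y\|$ and the radius for $g$. Let $\hat g$ be
$g$ preceded by truncation of each variable to $[-R_1,R_1]$. This map is
$\|\cdot\|_2$-Lipschitz on self-adjoint tuples, and so is $f$ on the ball of
radius $R_0$, with constants independent of the ambient algebra. As
$\hat g(f(X))=X$, we get $\|\hat g(f(\tilde X))-\tilde X\|_2<C\e$. For large $N$
the same inequality holds at every point of $\Omega_N$. Thus
$\|U_N-y\|_2\le\e$ forces $\|A_N-\hat g(y)\|_2\le C'\e$, and
\[
q_N\le(C''\e/\sqrt N)^{nN^2}/\operatorname{vol}\Omega_N .
\]
Lemma \ref{lem:vol} now gives \eqref{comp}. Dividing by $|\log\e|$ yields
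$\delta(Y)\ge\delta(X)$, and the hypothesis is symmetric.
\end{proof}

\section{Malnormal subgroups of $\F_2$.}

Let $G$ be the free group on $a=(a_1,a_2)$. Recall that $\Sigma\subset G$ is
malnormal if $\Sigma\cap g\Sigma g^{-1}=\{e\}$ for $g\notin\Sigma$. In this
section we find a malnormal subgroup which determines $a$ infinitesimally, and
we show that $a$ is regular over every finitely generated malnormal subgroup.
That random words generate a malnormal subgroup is well known (cf. \cite{Ji}).

\begin{lem}\label{lem:group}
There are positive words $v=(v_1,\dots,v_r)$ in $a_1,a_2$ such that:

(a) For every $m\ge0$ there is $w=(w_1,\dots,w_m)$ such that $(v,w)$ is a free
basis of a malnormal subgroup $\Lambda_m\subset G$.

(b) Let $\pi$ be the direct sum of a trivial unitary representation of $G$ and
one weakly contained in the regular representation. Every $1$-cocycle $b$ for
$\pi$ satisfies
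\[
\sum_j\|b(v_j)\|^2\ge\|b(a_1)\|^2+\|b(a_2)\|^2.
\]
\end{lem}

\begin{proof}
Let $\ell$ be a large multiple of $10$ and let $r=\ell^8$. Choose
$v_1,\dots,v_{r+2}$ independently, each of length $\ell$ or $\ell+1$ with
probability $1/2$, with independent uniform letters from $\{a_1,a_2\}$. Two
different positions carry the same subword of length $\ell/10$ with probability
$2^{-\ell/10}$. So with probability tending to one no such subword occurs twice.

In that case the folded Stallings graph is obtained from the rose of the $v_j$
by identifying common prefixes and common suffixes. It consists of a tree and
$r+2$ arcs of length at least $4\ell/5$, so the $v_j$ form a free basis. The
subgroup is malnormal if no nontrivial reduced word labels loops at two distinct
vertices \cite{KM}. Given two loops with the same label, we may assume, after
squaring, that the first runs through a whole arc. Along $4\ell/5$ edges of this
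arc, the second loop meets the base vertex at most once. It therefore contains
there a segment of some $v_j$ of length $2\ell/5$. By uniqueness of subwords the
loops agree on this segment, hence everywhere, as the graph is folded.

The same construction gives a malnormal subgroup of
$\langle v_{r+1},v_{r+2}\rangle$ of any rank $m$; let $w$ be a basis of it. In
the alphabet $v_1,\dots,v_{r+2}$, the graph of $\langle v,w\rangle$ is that of
$\langle w\rangle$ with $r$ loops added, each carrying a new letter. By the same
criterion, $\langle v,w\rangle$ is malnormal in
$\langle v_1,\dots,v_{r+2}\rangle$. Malnormality is transitive, so (a) holds.

For (b), let $\vec b=(b(a_1),b(a_2))$. We have
$\|b(g)\|^2=\langle\pi(Q_g)\vec b,\vec b\rangle$, where
$Q_g=[(\partial g/\partial a_i)^*(\partial g/\partial a_j)]\in M_2(\mathbb CG)$
is formed from the Fox derivatives. Averaging the inequality
$\|b(a_i)\|^2\le2\|b(a_ig)\|^2+2\|b(g)\|^2$ over the positive words $g$ of length
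$\ell$ gives $\pi(\E Q_{v_1})\ge1/8$.

The entries of $Q_{v_j}$ are supported in the ball of radius $2\ell$, and their
coefficients have total modulus at most $(\ell+1)^2$. So the entries of
$r^{-1}\sum_{j\le r}Q_{v_j}-\E Q_{v_1}$ have expected norm
$O(\ell^2/\sqrt r)=O(\ell^{-2})$, both in $L^2(LG)$ and in the trivial
representation. By Haagerup's inequality \cite{Haa}, an element supported in the
ball of radius $R\ge1$ satisfies $\|x\|\le CR^{3/2}\|x\|_2$ in $LG$. Their
expected norm in the regular representation is thus $O(\ell^{-1/2})$. With
probability tending to one we get $\sum_{j\le r}\pi(Q_{v_j})\ge r/16\ge1$ for all
$\pi$ as in (b).
\end{proof}

\begin{lem}\label{lem:reg}
Let $\Sigma\subset G$ be finitely generated and malnormal. The real and imaginary
parts of $a_1,a_2$ form a $K$-regular tuple over $L\Sigma$ for some $K$.
\end{lem}

\begin{proof}
Fix $g_1,\dots,g_p\in\{a_1^{\pm1},a_2^{\pm1}\}$. For $h\in\Sigma^p$ let
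$k(h)=\tau(\kappa_p(g_1h_1,\dots,g_ph_p))$. We will show that $|k(h)|\le16^p$,
and that $k(h)\ne0$ implies $\sum|h_l|\le Cp$. This suffices. Indeed, there are
only exponentially many such $h$, and by separate normality
\[
\tau(\kappa_p(g_1b_1,\dots,g_pb_p))=\sum_hk(h)\prod_l\tau(h_l^{-1}b_l).
\]

We have $k(h)=0$ unless $g_1h_1\cdots g_ph_p=e$, so assume this equality and
$p\ge2$. Put $x_l=g_1h_1\cdots h_{l-1}g_l$ and $P_l=x_l\Sigma$, with $l$ read
modulo $p$. Note that $x_lh_l$ is adjacent to $x_{l+1}$ in the Cayley tree.

Write $\kappa_p=\sum_{\pi\in NC(p)}\Mob(\pi,1)E_\pi$, where $\Mob$ is the
M\"obius function. The nested expectation $E_\pi(g_1h_1,\dots,g_ph_p)$ is $1$ if
$P_{\min V-1}=P_{\max V}$ for every block $V$ of $\pi$, and is $0$ otherwise. The
relations $\min V-1\sim\max V$ generate the Kreweras complement $\rho$ of $\pi$,
and $\Mob(\pi,1)=\Mob(0,\rho)$. Hence
\begin{equation}\label{mob}
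k(h)=\sum_\rho\Mob(0,\rho),
\end{equation}
summed over the $\rho\in NC(p)$ on whose blocks $l\mapsto P_l$ is constant. In
particular $|k(h)|\le16^p$.

Suppose $k(h)\ne0$. For a coset $P$ let $I_P=\{l:P_l=P\}$ and $n_P=|I_P|$. Fix
$P$ with $n_P>0$, and sort \eqref{mob} by the restriction $\rho'$ of $\rho$ to the
complement of $I_P$. Place the indices on a circle. The blocks of $\rho'$ cut the
disc into regions, which induce a partition $\sigma$ of $I_P$. The restriction of
$\rho$ to $I_P$ runs over all noncrossing partitions below $\sigma$. Since
$\Mob(0,\cdot)$ is multiplicative over blocks, the corresponding sum is zero
unless $\sigma$ is discrete. So for some $\rho'$, the points of $I_P$ lie in
distinct regions.

Starting from $l\in I_P$, go around the boundary of its region. We meet blocks of
$\rho'$ which carry cosets $Q_1,\dots,Q_s$ different from $P$; call this the
chain of $l$. Consecutive cosets in the chain are at distance at most one. The
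point $x_lh_l$ is adjacent to $Q_1$, and $x_l$ is adjacent to $Q_s$. Each
occurrence of a coset $Q$ in a chain is entered along an arc $(l'-1,l')$ of the
circle with $l'\in I_Q$, and each arc bounds only one region. Thus $Q$ occurs in
the chains of at most $\min(n_P,n_Q)$ points of $I_P$.

Choose $R\ge1$ so that the $R$-neighborhood $T_Q$ of each coset $Q$ is a subtree.
Let $\Delta$ be the cardinality of the ball of radius $R$ in $G$. Each vertex lies
in at most $\Delta$ of these subtrees. Also $|T_P\cap T_Q|\le\Delta^2$ for
$P\ne Q$. Indeed, for $y\in T_P\cap T_Q$ there are $u,u'$ of length at most $R$
with $yu\Sigma=P$ and $yu'\Sigma=Q$. If $y'$ has the same pair $(u,u')$, then
$y'y^{-1}$ fixes both cosets, and so $y'=y$ by malnormality.

The union of the $T_{Q_j}$ over the chain of $l$ is connected. It therefore
contains the geodesic from $x_l$ to $x_lh_l$, which also lies in $T_P$. Summing
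over $l$ and $P$, we find
\[
\sum_l|h_l|\le\Delta^2\sum_{P\ne Q,\ T_P\cap T_Q\ne\emptyset}\min(n_P,n_Q).
\]
We bound this sum by orienting the pairs, as in \cite{CN}. If two subtrees meet,
one of them contains the vertex of the other that is closest to $e$. For each $P$,
at most $\Delta$ subtrees contain that vertex of $T_P$. So the last sum is at most
$2\Delta\sum_Pn_P=2\Delta p$.
\end{proof}

\section{Free Cantor sums.}

Fix $v$ as in Lemma \ref{lem:group}, and let $\Lambda=\Lambda_0=\langle v\rangle$.
Let
\[
\Gamma=G_0*_\Lambda G_1*_\Lambda G_2*_\Lambda\cdots
\]
be the amalgam of countably many copies of $G$. We write $a^{(k)}$ and $w^{(k)}$
for the copies of $a$ and $w$ in $G_k$. Our examples are built from the sums
\begin{equation}\label{sums}
A=\sum_{k\ge0}\alpha_ka^{(k)},\qquad Y=\sum_{k\ge0}\beta_kw^{(k)},
\end{equation}
with summable positive coefficients. They are analogues of Cantor--Lebesgue
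measures, with digits that are free over $L\Lambda$. In entropies and dimensions,
a non-self-adjoint element stands for its real and imaginary parts.

We record two properties of $\Gamma$. First, it is residually finite. Indeed,
$\Lambda$ is closed in the profinite topology of $G$ \cite{Hall}. So each
nontrivial element of $\Gamma$ survives in an amalgam of copies of a finite
quotient $\bar G$ of $G$ over the image of $\Lambda$. That amalgam maps onto
$\bar G$ with free kernel.

Second, each $G_k$ is malnormal in $\Gamma$, and hence in $\Gamma*\F_\infty$. In
the Bass--Serre tree, a path between two cosets of $G_k$ passes through an
intermediate coset of some $G_j$. The stabilizers of its two edges there intersect
trivially, because $\Lambda$ is malnormal in $G$.

\subsection{Recovering the digits.}

Let $M=L(\Gamma*\F_\infty)$, let $\Na\subset M$ be any von Neumann subalgebra, and
put $x^\circ=x-E_\Na x$. We view pairs as elements of $M\oplus M$ with the trace
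$\tau\oplus\tau$. Let $d(x,s)$ be the trace of the spectral projection
$1_{(s,\infty)}(|x|)$. Recall that $d(x+y,s+s')\le d(x,s)+d(y,s')$ and
$d(x,s)\le s^{-p}\|x\|_p^p$.

\begin{lem}\label{lem:one}
There are $p\in(1,2)$, $\eta\in(0,1)$ and $C$, depending only on $v$, such that
$e_k=(a^{(k)})^\circ$ can be written as $f_k+g_k$ with
\[
\|f_k\|_2\le C\|v^\circ\|_2,\qquad
\|g_k\|_p^p\le C\big(\|v^\circ\|_2^2+d(e_k,\eta)\big).
\]
\end{lem}

\begin{proof}
We drop the index $k$ from $a^{(k)}$ and $e_k$. Let $J:L^2(M)^2\to L^2(M)^r$ be
the differential at $a$ of the polynomial map $v(\cdot)$. Let $G_k$ act on
$L^2(M)$ by conjugation. For $h\in L^2(M)^2$, let $b$ be the cocycle with
$b(a_i)=h_ia_i^{-1}$. Then $(Jh)_j=b(v_j)v_j$.

By malnormality, every nontrivial element of $\Gamma*\F_\infty$ has trivial or
cyclic centralizer in $G_k$. So the conjugation representation on
$L^2(M)\ominus\mathbb C$ is weakly contained in the regular one, and Lemma
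\ref{lem:group}(b) gives $J^*J\ge1$.

The entries of $J$ and $J^*$ are finite sums of two-sided multiplications by
unitaries, so they are bounded on every $L^q$. For small $\gamma>0$, the operator
$1-\gamma J^*J$ has norm less than one on $L^2$. By interpolation, the same is true
on $L^p$ for some $p\in(1,2)$. Thus $J^\dagger=(J^*J)^{-1}J^*$ is a left inverse of
$J$ bounded on both $L^2$ and $L^p$. All these bounds depend only on $v$.

Let $\bar a=E_\Na a$, and expand $v=v(\bar a+e)$ in powers of $e$. The constant
term lies in $\Na$. The linear term has zero expectation onto $\Na$, and it differs
from $Je$ by terms containing at least two factors $e$. Since $\|e\|\le2$,
H\"older's inequality gives
\[
v^\circ=Je+Q,\qquad\|Q\|_p\le C\|e\|_{2p}^2 .
\]
Put $f=J^\dagger v^\circ$ and $g=-J^\dagger Q$. Then
\[
\|g\|_p^p\le C\|e\|_{2p}^{2p}=2pC\int_0^2s^{2p-1}d(e,s)\,ds .
\]
For $s\le\eta$ use $d(e,s)\le4s^{-2}\|f\|_2^2+2^ps^{-p}\|g\|_p^p$. For $s>\eta$ use
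$d(e,s)\le d(e,\eta)$. As $p>1$, we obtain
\[
\|g\|_p^p\le C'\big(\|f\|_2^2+\eta^p\|g\|_p^p+d(e,\eta)\big),
\]
with $C'$ independent of $\eta<1$. Choose $\eta$ so that $C'\eta^p\le1/2$.
\end{proof}

\begin{lem}\label{lem:all}
There is $\lambda\in(0,1/2]$, depending only on $v$, such that:

(a) If $\alpha_{k+1}\le\lambda\alpha_k$ for all $k$, then $W^*(v,A)=L\Gamma$.

(b) Let $\alpha_k=\beta_k=\lambda^k$. If $\|v^\circ\|,\|A^\circ\|\le\e$ with
$0<\e\le\lambda$, then $\|Y^\circ\|_p\le C\e$. Here $C$ depends on $v$ and $w$, but
not on $\Na$ or $\e$.
\end{lem}

\begin{proof}
We first require $15\lambda\le\eta$.

(a) Take $\Na=W^*(v,A)$, so that $\sum\alpha_je_j=0$. If $e_j=0$ for $j<k$, then
$\|e_k\|\le4\lambda\le\eta$. Lemma \ref{lem:one} then gives $e_k=0$.

(b) Let $k_0$ be the largest integer with $\lambda^{k_0+1}\ge\e$. Put
$\Sigma_k=\sum_{j\le k}\lambda^j\|g_j\|_p$, with $\Sigma_{-1}=0$. Since
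$A^\circ=\sum\lambda^je_j$, for $k\le k_0$ we have
\[
\Big\|e_k+\lambda^{-k}\sum_{j<k}\lambda^jf_j+\lambda^{-k}\sum_{j<k}\lambda^jg_j\Big\|
\le5\lambda\le\eta/3 .
\]
Hence $d(e_k,\eta)\le C(\lambda^{-k}\e)^2+C(\lambda^{-k}\Sigma_{k-1})^p$. Set
$\gamma=2/p-1>0$. Lemma \ref{lem:one} gives
\[
\Sigma_k\le C_1\big(\Sigma_{k-1}+\e(\lambda^{-k}\e)^\gamma\big),
\]
where $C_1$ does not depend on $\lambda$. Now fix $\lambda$ so that also
$2C_1\lambda^\gamma\le1$. By induction, $\Sigma_k\le2C_1\e(\lambda^{-k}\e)^\gamma$,
and so $\Sigma_{k_0}\le2C_1\e$. Adding the $f_j$ and the tail $j>k_0$, we get
$\sum_j\lambda^j\|e_j\|_p\le C\e$.

Finally, regard $w$ as a tuple of $*$-monomials. Then
\[
\|(w^{(j)})^\circ\|_p\le2\|w(a^{(j)})-w(E_\Na a^{(j)})\|_p\le C\|e_j\|_p,
\]
and (b) follows by summation.
\end{proof}

\subsection{Hiding a digit.}

When the digit $a^{(k)}$ is well below the level of the noise, matrix models can
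treat the $m$ words $w^{(k)}$ as independent variables. We will use the following
consequence of Szarek's covering estimates \cite{Sz}. For a universal constant
$C_0$, every $\|\cdot\|_2$-ball of radius $\sigma$ has Haar measure at most
$(C_0\sigma)^{N^2}$ in $U(N)$.

\begin{lem}\label{lem:hide}
Let $m\ge r+2$ and $n=2(r+2+m)$. There are $\theta_0,C>0$, depending only on $v$
and $w$, and a universal $c>0$, with the following property. Let
$V=(\gamma v,A,Y)$, with $\gamma>0$ and $A,Y$ as in \eqref{sums}. Suppose that
$\alpha_k\le\theta_0\e$. Then:

(a) $\chi(V+\sqrt2\,\e S)\ge n\log\e+m\log(\beta_k/\e)-C$.

(b) If $\beta_k\le\e$ and $\Na=W^*(V+\sqrt2\,\e S)$, then
$\|Y^\circ\|_2^2\ge cm\beta_k^2$.
\end{lem}

\begin{proof}
Let $B$ be the von Neumann algebra generated by the $G_j$ with $j\ne k$, and let
$D=W^*(v,w^{(k)})\cong L\Lambda_m$. For suitable tuples $b',b''$ in $B$,
\[
Y=b''+\beta_kw^{(k)},\qquad V+\e S=(b',Y)+\e y,\qquad
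y=S+\frac{\alpha_k}\e\,(0,a^{(k)},0).
\]
By Lemma \ref{lem:reg} and Proposition \ref{prop:real}, which supplies $\theta_0$,
there is a trace-preserving embedding of $W^*(D,y)$ in $D*L\F_\infty$. It fixes $D$
and sends $y$ to a tuple $z$ with $\|z\|\le3$.

Now $W^*(D,y)\subset LG_k*W^*(S)$ is free from $B$ with amalgamation over
$L\Lambda$. Also $D=L\Lambda*W^*(w^{(k)})$. So the embedding extends, by the
identity on $B$, to
\[
W^*(B,D,y)\hookrightarrow B*_{L\Lambda}(D*L\F_\infty)=B*W^*(w^{(k)})*L\F_\infty .
\]
By residual finiteness, $B$ has deterministic matrix models. We model $w^{(k)}$ by
an $m$-tuple $W_N$ of independent Haar unitaries, and $z$ by means of (M). This
gives
\[
Y_N=b_N''+\beta_kW_N,\qquad U_N=(b_N',Y_N)+\e z_N,\qquad(U_N,Y_N)\to(V+\e S,Y),
\]
where $b_N=(b_N',b_N'')$ is deterministic and uniformly bounded, and $\|z_N\|\le3$.

(a) If $U_N$ lies in a given ball of radius $\e$, then each of the $m$ unitaries
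lies in a given ball of radius $7\e/\beta_k$. So $q_N\le(7C_0\e/\beta_k)^{mN^2}$,
and Lemma \ref{lem:vol} applies.

(b) Put $V_N=U_N+\e S_N$. Then $(V_N,Y_N)\to(V+\sqrt2\,\e S,Y)$. We have
$\|U_N-b_N\|\le4\e$ and $n\le4m$. Comparing with the Gaussian law of $b_N+\e S_N$,
we get
\[
I(W_N;V_N)\le I(U_N;V_N)\le\frac{N^2}{2\e^2}\,\E\|U_N-b_N\|_2^2\le32mN^2 .
\]
Suppose that $\|Y^\circ\|_2^2<\sigma^2m\beta_k^2$, with $2C_0\sigma<1$. Then for
some tuple $P$ of polynomials, the event
\[
\|Y_N-P(V_N)\|_2^2<\sigma^2m\beta_k^2
\]
has probability tending to one. On this event, at least $m/2$ of the unitaries are
within $2\sigma$ of matrices determined by $V_N$. So under the product of the laws
of $W_N$ and $V_N$, it has probability at most $2^m(2C_0\sigma)^{mN^2/2}$. The data
processing inequality now gives $32m\ge\frac m2\log\frac1{2C_0\sigma}$. This bounds
$\sigma$ from below by a universal constant.
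\end{proof}

\section{Failure of invariance and of the fractal formula.}

We can now prove the two negative results announced in the introduction. The first
is that $\delta^*$ changes under a diagonal linear map.

\begin{thm}\label{thm:star}
Let $X=(v,\sum\lambda^ka^{(k)})$, viewed as a self-adjoint tuple of length
$n_0=2r+4$. It generates $L\Gamma$. For $m\ge r+2$ let $Y=\sum\lambda^kw^{(k)}$.
There is $c'>0$, independent of $m$, such that
\[
\delta^*(\theta X,Y)\ge c'm\quad\text{for all small }\theta>0,\qquad
\limsup_{\theta\to\infty}\delta^*(\theta X,Y)\le n_0 .
\]
\end{thm}

\begin{proof}
Generation is Lemma \ref{lem:all}(a). Let $V=(\theta X,Y)$, of length $n$, and let
$\Na=W^*(V+\e S)\subset M$. The conjugate variables of $V+\e S$ are
$\e^{-1}E_\Na S_i$ \cite{V5}, and $V^\circ=-\e S^\circ$. Hence
\[
F(\e):=n-\e^2\Phi^*(V+\e S)=\|S^\circ\|_2^2=\e^{-2}\|V^\circ\|_2^2 .
\]
By definition, $\delta^*(V)$ lies between the lower and upper limits of $F$ at $0$.

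Let $\theta\le\theta_0$ and $\e\le1$. Choose $k$ with $\lambda\e<\lambda^k\le\e$.
Lemma \ref{lem:hide}(b) applies with $\alpha_j=\theta\lambda^j$ and
$\beta_j=\lambda^j$. It gives $F(\sqrt2\,\e)\ge c\lambda^2m/2$, and $\lambda$ does
not depend on $m$.

For any $\theta$, the identity $V^\circ=-\e S^\circ$ gives
$\|v^\circ\|,\|A^\circ\|\le8\e/\theta$, where $A=\sum\lambda^ka^{(k)}$, and also
$\|Y^\circ\|\le8\e$. By Lemma \ref{lem:all}(b), for small $\e$,
\[
\|Y^\circ\|_2^2\le\|Y^\circ\|^{2-p}\,\|Y^\circ\|_p^p\le C\e^2\theta^{-p}.
\]
Each of the other $n_0$ coordinates contributes at most $1$ to $F$. Thus
$\delta^*(V)\le n_0+C\theta^{-p}$, with $C$ independent of $\theta$.
\end{proof}

The bounds on $F$ hold at all small scales. So the theorem is also true for the
variant $\delta^\star=\limsup_{\e\to0}F(\e)$ of \cite{CS}.

\begin{cor}
The difference $\delta^*-\delta$ is unbounded on the generating tuples of $L\Gamma$.
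\end{cor}

\begin{proof}
By Theorem \ref{thm:inv}, $\delta(\theta X,Y)$ does not depend on $\theta>0$. Since
$\delta\le\delta^*$, letting $\theta\to\infty$ shows that it is at most $n_0$. Now
take $m$ large and $\theta$ small.
\end{proof}

The second result is that $\delta$ is not given by the fractal formula \eqref{jung}.

\begin{thm}\label{thm:delta0}
For every $m$ there is a self-adjoint tuple $V$ generating $L\Gamma$ with
$\delta_0(V)\le2$ and $\delta(V)\ge m$.
\end{thm}

\begin{proof}
We may assume $m\ge r+2$. Let $Z_k=(a^{(0)},\dots,a^{(k)})$, and let $\Gamma_k$ be
the group it generates. By \cite{CS,MS},
\[
\delta_0(Z_k)\le b_1^{(2)}(\Gamma_k)+1=\dim_{L\Gamma_k}Z^1(\Gamma_k,\ell^2\Gamma_k).
\]
A cocycle that vanishes on $a^{(0)}$ vanishes on $v$, and hence on every $G_j$ by
Lemma \ref{lem:group}(b). So this dimension is at most $2$. By \eqref{jung} we can
choose $\beta_0<1$ and $\beta_{k+1}\le\lambda\beta_k$ such that
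\[
\mathbb K_\e(Z_k)\le\Big(2+\frac1{k+1}\Big)|\log\e|\qquad\text{for }\e\le\beta_k.
\]
Put $\alpha_k=\beta_k^{k+1}$ and $V=(v,A,Y)$. By Lemma \ref{lem:all}(a), $V$
generates $L\Gamma$.

Let $\beta_{k+1}<\e\le\beta_k$. Truncating the sums \eqref{sums} gives a polynomial
map $F_k$ with $\|V-F_k(Z_k)\|_2<C\e$. On tuples of norm at most $2$, this map is
$C$-Lipschitz for $\|\cdot\|_2$. In both statements $C$ is independent of $k$. Since
$Z_k$ lies in $W^*(V)$, every sufficiently good microstate for $V$ extends to a
microstate for $(V,Z_k)$ of any prescribed precision, with the new matrices of norm
at most $2$. It therefore lies within $C\e$ of the image under $F_k$ of a microstate
for $Z_k$. This shows that $\mathbb K_{C'\e}(V)\le\mathbb K_\e(Z_k)$, with $C'$
independent of $k$. By \eqref{jung}, $\delta_0(V)\le2$.

On the other hand, let $\e_k=\alpha_k/\theta_0$. Then $\log\beta_k/\log\e_k\to0$,
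and Lemma \ref{lem:hide}(a) gives
\[
\delta(V)\ge\limsup_{k\to\infty}\frac{m\log(\beta_k/\e_k)-C}{|\log\e_k|}=m.\qedhere
\]
\end{proof}

\end{document}
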